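\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage[margin=2.7cm]{geometry}
\allowdisplaybreaks

\newcommand{\R}{\mathbb R}
\newcommand{\A}{\mathcal A}
\newcommand{\Mx}{\mathcal M}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\II}{\mathrm{II}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\nb}{\nabla}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\title{\Large\bf A second order Calder\'on--Zygmund estimate for the
$p$-Laplacian in convex domains and in manifolds under
curvature-dimension condition
\footnotetext{2020 {\it Mathematics Subject Classification:}
35J92 $\cdot$ 35B65 $\cdot$ 58J05}}
\author{Claude}
\date{Autonomous unpublished manuscript}

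\begin{document}
\maketitle

\begin{center}
\begin{minipage}{13.5cm}\small
\noindent{\bf Abstract.}\quad
Let $1<p<\infty$ and $1<q\le2$. For the Dirichlet and Neumann problems for
$-\Delta_pu=f$ in a bounded convex domain, we prove that
$\|\nb(|\nb u|^{p-2}\nb u)\|_{L^q}\le C(n,p,q)\|f\|_{L^q}$, together with a
weak type bound at $q=1$. The range of $q$ is optimal for every $p$ and every
dimension $n\ge2$. These bounds follow from a local estimate in weighted
manifolds with empty or convex boundary, whose constant depends on the geometry
only through the Bakry--\'Emery curvature-dimension condition.
\end{minipage}
\end{center}

\section{Introduction}

Let $\Omega\subset\R^n$, $n\ge2$, be a bounded convex domain, and let $u$ solve
$-\Delta u=f$ with zero Dirichlet or Neumann data. Then
\begin{equation}\label{lin}
\|\nb^2u\|_{L^q(\Omega)}\le C\|f\|_{L^q(\Omega)}\quad\text{for }1<q\le2.
\end{equation}
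The case $q=2$ comes from an integration by parts. The case $q<2$ is due to
Adolfsson \cite{A} and Fromm \cite{F} for the Dirichlet problem, and to
Adolfsson--Jerison \cite{AJ} for the Neumann problem. On complete manifolds, a
lower Ricci bound plays the role of convexity. Under this assumption alone,
Cao--Cheng--Thalmaier \cite{CCT} proved
$\|\nb^2u\|_{L^q}\le C(\|\Delta u\|_{L^q}+\|u\|_{L^q})$ for $1<q<2$; see
G\"uneysu--Pigola \cite{GP} for earlier work. For large $q$ this can fail even
in positive curvature \cite{MV}.

For the $p$-Laplace equation
$$-\Delta_pu=-\dv(|\nb u|^{p-2}\nb u)=f,\qquad 1<p<\infty,$$
the quantity expected to have one more derivative than $f$ is the
{\it stress field}
$$\sigma=|\nb u|^{p-2}\nb u.$$
The second order Calder\'on--Zygmund problem asks for which $q$ one has
\begin{equation}\label{problem}
f\in L^q\quad\Longrightarrow\quad\sigma\in W^{1,q};
\end{equation}
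its local form is stated as a conjecture in \cite[Section 1]{GM}. After work of
Lou \cite{Lou}, Cianchi--Maz'ya \cite{CM18} proved \eqref{problem} for $q=2$,
both locally and in convex domains. This $L^2$ theory was extended to related
operators by Miao--Peng--Zhou \cite{MPZ}, and to $RCD$ spaces, for a range of
$p$, by Benatti--Violo \cite{BV}. Under the curvature-dimension condition,
Liu--Zhang--Zhou \cite{LZZ} obtained quantitative $W^{1,2}$ bounds for
nonlinear functions of $\nb\ln w$, where $w$ is a positive weighted
$p$-harmonic function.

For $q\ne2$, the results we know of are Euclidean. Avelin--Kuusi--Mingione
\cite{AKM} proved that $\sigma\in W^{s,1}_\loc$ for all $s<1$ when $f$ is a
measure and $p>2-1/n$. Guarnotta--Mosconi \cite{GM} proved \eqref{problem}
locally when $q$ or $p$ is close to $2$. Maximal Calder\'on--Zygmund estimates
for such equations are also the subject of the recent preprint \cite{DKM} of
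De Filippis--Kuusi--Mingione. We have not compared our statements with theirs in
detail, we use nothing from that paper, and we claim no novelty for interior
estimates in $\R^n$.

Our purpose is to solve \eqref{problem} in convex domains, up to the boundary,
and to prove the corresponding estimate under a lower Ricci bound. To our
knowledge, both questions were open for $p\ne2$ and $1<q<2$.

We begin with convex domains. Consider
\begin{equation}\label{bvp}
-\Delta_pu=f\ \text{ in }\Omega,\qquad
u=0\ \text{ on }\partial\Omega\quad\text{or}\quad
\partial_\nu u=0\ \text{ on }\partial\Omega,
\end{equation}
where $f\in L^1(\Omega)$, and $\int_\Omega f\,dx=0$ in the Neumann case. The
solution is understood as the generalized solution of \cite{CM17,CM18}. It is
unique, up to a constant in the Neumann case, and we need only the following
property of it. If $f_k\in C_c^\infty(\Omega)$ converge to $f$ in $L^1(\Omega)$,
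and have mean zero in the Neumann case, then the weak solutions $u_k$ with data
$f_k$ satisfy $\nb u_k\to\nb u$ a.e.\ along a subsequence. For bounded $f$ it
is the usual weak solution.

\begin{thm}\label{thm1}
Let $n\ge2$ and $1<p<\infty$. Let $\Omega\subset\R^n$ be a bounded convex
domain, and let $\sigma$ be the stress field of the solution to either problem
in \eqref{bvp}.
\begin{enumerate}
\item[(i)] If $1<q\le2$ and $f\in L^q(\Omega)$, then $\sigma\in W^{1,q}(\Omega)$ and
\begin{equation}\label{main1}
n^{-1/2}\|f\|_{L^q(\Omega)}\le\|\nb\sigma\|_{L^q(\Omega)}
\le C(n,p,q)\|f\|_{L^q(\Omega)}.
\end{equation}
\item[(ii)] If $f\in L^1(\Omega)$, then $\sigma$ is approximately differentiable
a.e., and its approximate gradient satisfies
\begin{equation}\label{weak1}
\sup_{\lambda>0}\lambda\,|\{x\in\Omega:|\nb\sigma(x)|>\lambda\}|
\le C(n,p)\|f\|_{L^1(\Omega)}.
\end{equation}
\item[(iii)] Let $q=1$ or $q>2$. For either boundary condition there are a
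bounded convex domain $\Omega$ and $f\in L^q(\Omega)$ such that
$\sigma\notin W^{1,q}(\Omega)$.
\end{enumerate}
\end{thm}

Thus \eqref{problem} holds in all bounded convex domains if and only if
$1<q\le2$.

Next, let $(M^n,g)$ be a connected, metrically complete smooth Riemannian
manifold with $n\ge2$ and with smooth, possibly empty, boundary. Let
$h\in C^\infty(M)$ and $dm=e^{-h}d{\rm vol}_g$. In a relatively open set
$\Omega\subset M$ consider
\begin{equation}\label{eq}
-e^h\dv(e^{-h}|\nb u|^{p-2}\nb u)=f,
\end{equation}
with the zero Dirichlet or Neumann condition on $\Omega\cap\partial M$. In the
notation of Section 2, we assume that for some $\kappa\ge0$ and
$n\le N<\infty$,
\begin{equation}\label{H}
Ric_h^N\ge-\kappa,\qquad \II\ge0,\qquad
\text{and, in the Dirichlet case,}\quad \tr\II\ge\partial_\nu h.
\end{equation}
If $h=0$, $N=n$ and $\partial M=\emptyset$, this is just $Ric_g\ge-\kappa$. We
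write $\fint_E$ for the average over $E$ with respect to $m$, and $tB=B(z,tr)$
if $B=B(z,r)$.

\begin{thm}\label{thm2}
Assume \eqref{H} and let $1<p<\infty$. Let $u$ be a weak solution to \eqref{eq}
in $\Omega$ with $f\in L^1_\loc(\Omega)$ and with stress field $\sigma$. Let
$B=B(z,r)$ satisfy $4B\Subset\Omega$ and $\sqrt\kappa\,r\le K$.
\begin{enumerate}
\item[(i)] If $1<q\le2$ and $f\in L^q_\loc(\Omega)$, then
$\sigma\in W^{1,q}_\loc(\Omega)$ and
\begin{equation}\label{main2}
\Big(\fint_B|\nb\sigma|^q\,dm\Big)^{1/q}\le C(N,p,q,K)
\Big[\Big(\fint_{4B}|f|^q\,dm\Big)^{1/q}+\frac1r\fint_{4B}|\sigma|\,dm\Big].
\end{equation}
In particular, if $\Omega=M$ and $f,\sigma\in L^q(M)$, then
\begin{equation}\label{global}
\|\nb\sigma\|_{L^q(M)}\le C(N,p,q)
\big(\|f\|_{L^q(M)}+\sqrt\kappa\,\|\sigma\|_{L^q(M)}\big).
\end{equation}
\item[(ii)] For every $\lambda>0$ there is a vector field $X\in W^{1,2}(B)$ with
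\begin{equation}\label{lusin}
\lambda\,m(B\cap\{X\ne\sigma\})+\frac1\lambda\int_B|\nb X|^2\,dm
\le C(N,p,K)\int_{4B}\Big(|f|+\frac{|\sigma|}r\Big)\,dm.
\end{equation}
In particular, $\sigma$ is approximately differentiable a.e., and the
right-hand side of \eqref{lusin} bounds
$\lambda\,m(B\cap\{|\nb\sigma|>\lambda\})$.
\end{enumerate}
\end{thm}

No upper curvature bound and no lower bound on the volume or on the injectivity
radius is needed.

We now outline the proof. Parts (i) and (ii) of Theorem \ref{thm1} follow from
Theorem \ref{thm2} by approximating the domain. For Theorem \ref{thm2} we start
from the idea of \cite{LZZ}: regularize the equation, integrate the Bochner
formula against a power of $|\nb u|^2+\epsilon$, and show by a pointwise matrix
inequality that the resulting quadratic form controls the Hessian. For the
parameter $\gamma=4-p$ of that paper, the weighted form is
$$Q(\sigma)=\tr(\nb\sigma\circ\nb\sigma).$$
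The pointwise inequality becomes $|\nb\sigma|^2\le CQ(\sigma)$, and the Bochner
formula bounds $\int Q(\sigma)$ by $\int(f^2+\kappa|\sigma|^2)$. The second
fact holds for all vector fields with the right boundary behaviour, and not
only for stress fields. This lets us go below $L^2$.
\begin{enumerate}
\item[(i)] On a ball, we compare $\sigma$ in $L^1$ with the stress field of a
solution to the homogeneous equation. The error is at most a multiple of the
mass of $f$ plus an arbitrarily small multiple of the oscillation of the
{\it scalar} function $|\sigma|$; see Lemma \ref{comp}. Affine functions and
constant vector fields, which are not available here, are never used.
\item[(ii)] We make this replacement on the Whitney balls of the set where a
maximal function of the data exceeds $\lambda$, and glue the new fields into one
field $X$.
\item[(iii)] The pointwise inequality fails for $X$, but the defect is a sum of
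terms $Q(V_j)$, where $V_j$ is the difference between a local piece and $X$.
A second use of the Bochner formula turns these into lower order terms, and the
curvature and boundary terms again have the good sign. By (i) the defect can be
absorbed; see Lemma \ref{key}. Integration in $\lambda$ gives \eqref{main2}.
\end{enumerate}

We do not address the interior problem for $q>2$, whose endpoint $q=\infty$ is
tied to the $C^{p'}$ conjecture (see \cite{GM}). Nor do we treat systems or
nonsmooth $RCD$ spaces.

\section{Preliminaries}

Let $\nu$ be the outer unit normal of $\partial M$, and let
$\II(\xi,\xi)=\la\nb_\xi\nu,\xi\ra$. Set
$$\dv_hX=e^h\dv(e^{-h}X),\qquad Ric_h=Ric_g+\nb^2h,\qquad
Ric_h^N=Ric_h-\frac{dh\otimes dh}{N-n}.$$
If $N=n$, then $h$ is required to be constant and the last term is omitted. We
assume \eqref{H} throughout, so that $Ric_h\ge-\kappa$. Open sets and balls are
relative to $M$ and may contain points of $\partial M$. Integrals are taken with
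respect to $m$.

For an open set $U$, the space of test functions $\mathcal T(U)$ is
$C_c^\infty(U)$ in the Neumann case and $C_c^\infty(U\setminus\partial M)$ in
the Dirichlet case. Its closure in $W^{1,p}$ is denoted by $\mathcal V(U)$. A
{\it weak solution} to \eqref{eq} is a function $u\in W^{1,p}_\loc(\Omega)$,
with zero trace on $\Omega\cap\partial M$ in the Dirichlet case, such that
$\int\la\sigma,\nb\phi\ra=\int f\phi$ for all $\phi\in\mathcal T(\Omega)$.

In Sections 2 and 3 we have $\sqrt\kappa\,r\le K$, and the balls in our
estimates have radius at most $20r$. The positive constants $c,C,\gamma$ depend
only on $N,p,K$, unless a subscript shows a further dependence.

Under \eqref{H}, $(M,d,m)$ is a geodesic $CD(-\kappa,N)$ space; see \cite{Han}
for the case with boundary. It therefore satisfies the Bishop--Gromov inequality
\cite{St} and a weak $(1,1)$-Poincar\'e inequality \cite{Ra}, and hence the
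Sobolev--Poincar\'e inequality on balls \cite[Sections 5 and 9]{HK}. That is,
for a ball $B$ of radius $\rho$ and $\chi=\frac N{N-1}$,
\begin{equation}\label{SP}
m(B)\le Ct^{-N}m(tB)\quad(0<t\le1),\qquad
\Big(\fint_B|\psi-\psi_B|^\chi\Big)^{1/\chi}\le C\rho\fint_B|\nb\psi|,
\end{equation}
where $\psi_B=\fint_B\psi$. If $\psi$ vanishes on half of $B$, then $\psi_B$ can
be dropped. We write
$$\osc(\psi;B)=\fint_B|\psi-\psi_B|.$$
Applying \eqref{SP} to $|\psi|^q$ and interpolating $L^q$ between $L^1$ and
$L^{q\chi}$, we get
\begin{equation}\label{interp}
\Big(\fint_B|\psi|^q\Big)^{1/q}\le\theta\rho\Big(\fint_B|\nb\psi|^q\Big)^{1/q}
+C\theta^{-N}\fint_B|\psi|\qquad(1\le q\le2,\ 0<\theta\le1).
\end{equation}
Since $|\nb|X||\le|\nb X|$, inequality \eqref{interp} also holds for vector
fields.

We use the following iteration lemma \cite[Lemma 6.1]{Gi}. If $T\ge0$ is bounded
on $[s_0,s_0+1]$ and $H_1,H_2\ge0$, then
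\begin{equation}\label{iter}
T(s)\le\tfrac12T(t)+H_1+H_2(t-s)^{-\gamma}\ \text{ for all }s<t
\quad\Longrightarrow\quad T(s_0)\le C_\gamma(H_1+H_2).
\end{equation}

Regard $\nb X$ as the endomorphism $\xi\mapsto\nb_\xi X$, and put
$Q(X)=\tr(\nb X\circ\nb X)$. Commuting covariant derivatives gives the Bochner
formula for vector fields:
\begin{equation}\label{boch}
\dv_h(\nb_YX)=\tr(\nb X\circ\nb Y)+\la Y,\nb\dv_hX\ra+Ric_h(X,Y).
\end{equation}
We call a smooth vector field {\it admissible} if, along $\partial M$, it is
tangent to $\partial M$ in the Neumann case and normal to $\partial M$ in the
Dirichlet case. Admissibility is preserved by sums and by multiplication with
smooth functions.

\begin{lem}\label{reilly}
Let $X$ be admissible in an open set $U$. Then
\begin{equation}\label{bdry}
\la\nb_XX-(\dv_hX)X,\nu\ra\le0\quad\text{on }U\cap\partial M,
\end{equation}
and for every $0\le\phi\in C_c^\infty(U)$,
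\begin{equation}\label{intboch}
\int\phi\,Q(X)\le\int\phi\,[(\dv_hX)^2+\kappa|X|^2]
+\int|\nb\phi||X|(|\nb X|+|\dv_hX|).
\end{equation}
\end{lem}

\begin{proof}
If $X$ is tangent, the left-hand side of \eqref{bdry} is $-\II(X,X)$. If
$X=\psi\nu$ on $\partial M$, then
$\dv_hX=\la\nb_\nu X,\nu\ra+\psi(\tr\II-\partial_\nu h)$ there, so the left-hand
side is $-\psi^2(\tr\II-\partial_\nu h)$. This proves \eqref{bdry}. By
\eqref{boch},
$$\dv_h\big(\nb_XX-(\dv_hX)X\big)=Q(X)-(\dv_hX)^2+Ric_h(X,X).$$
Multiply by $\phi$, integrate by parts and use \eqref{bdry}.
\end{proof}

We turn to the regularized operator. For $c_0,\epsilon>0$ let
$$a(t)=c_0(t^2+\epsilon)^{\frac{p-2}2},\qquad b(t)=ta(t),\qquad
\A(\xi)=a(|\xi|)\xi.$$
No constant below depends on $c_0$ or $\epsilon$. Put $\alpha=\min\{1,p-1\}$ and
$\beta=\max\{1,p-1\}$. Then $\alpha\le tb'(t)/b(t)\le\beta$, so
\begin{equation}\label{growth}
L^\alpha b(t)\le b(Lt)\le L^\beta b(t)\qquad(L\ge1).
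\end{equation}
With $\ell=|\xi|+|\xi'|$, the standard monotonicity inequalities read
\begin{equation}\label{mono}
|\A(\xi)-\A(\xi')|\approx a(\ell)|\xi-\xi'|,\qquad
\la\A(\xi)-\A(\xi'),\xi-\xi'\ra\approx a(\ell)|\xi-\xi'|^2,
\end{equation}
with constants depending only on $p$.

A {\it regular solution} in $U$ with datum $f$ is a function $u\in C^\infty(U)$
which satisfies the boundary condition on $U\cap\partial M$ and
\begin{equation}\label{reg}
-\dv_h\A(\nb u)=f.
\end{equation}
Its stress field $\A(\nb u)$ is admissible. If $f$ is smooth, every weak
solution to \eqref{reg} with this boundary condition is regular. Indeed, it is
locally bounded and has a locally H\"older continuous gradient up to
$\partial M$ \cite{Di,Li} (see also \cite{An}), and Schauder theory then applies
because $\epsilon>0$.

The following {\it normalization} will be convenient. Given $\Lambda_0>0$, choose
$L$ with $b(L)=\Lambda_0$, and replace $(u,b,f)$ by
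$(u/L,\,b(L\,\cdot)/\Lambda_0,\,f/\Lambda_0)$. This changes only $c_0$ and
$\epsilon$ in the operator, divides the stress field by $\Lambda_0$, and gives
$b(1)=1$.

The next lemma is the pointwise inequality mentioned in the introduction. It is
known in several forms; see \cite{CM18,GM,LZZ}.

\begin{lem}\label{point}
If $u$ is smooth and $\sigma=\A(\nb u)$, then
$|\nb\sigma|^2\le\frac\beta\alpha Q(\sigma)$.
\end{lem}

\begin{proof}
We have $\nb\sigma=a(|\nb u|)A\circ\nb^2u$, where
\begin{equation}\label{matrix}
A={\rm Id}+(p-2)\frac{\nb u\otimes\nb u}{|\nb u|^2+\epsilon}
\end{equation}
is symmetric with eigenvalues $\lambda_i\in[\alpha,\beta]$. In an orthonormal
eigenbasis of $A$, one has $Q(\sigma)=a^2\sum_{i,j}\lambda_i\lambda_ju_{ij}^2$
and $|\nb\sigma|^2=a^2\sum_{i,j}\lambda_i^2u_{ij}^2$.
\end{proof}

Finally, we need a gradient bound for the homogeneous equation.

\begin{lem}\label{lip}
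Let $v$ be a regular solution in a ball $4B$ with datum $0$. For
$1\le s<t\le3$,
$$\sup_{sB}|\A(\nb v)|\le C(t-s)^{-\gamma}\fint_{tB}|\A(\nb v)|.$$
\end{lem}

\begin{proof}
Write $\sigma_v=\A(\nb v)$. We may assume that the average is not zero, and then
normalize so that it equals $1$ and $b(1)=1$. Let
$\psi=\int_0^{|\nb v|}b(y)\,dy$, which is smooth and comparable to
$|\nb v||\sigma_v|$. Define $A$ by \eqref{matrix} with $v$ in place of $u$. Then
$\nb_{\nb v}\sigma_v=A\nb\psi$, and \eqref{boch} gives
$$\dv_h(A\nb\psi)=a(|\nb v|)\big[\tr(A\circ\nb^2v\circ\nb^2v)
+Ric_h(\nb v,\nb v)\big]\ge-C\kappa\psi.$$
Moreover, $\la A\nb\psi,\nu\ra\le0$ on $\partial M$, by \eqref{bdry} applied to
$\sigma_v$. Hence $\int\la A\nb\psi,\nb\phi\ra\le C\kappa\int\psi\phi$ for all
$0\le\phi\in C_c^\infty(4B)$, including those which do not vanish on
$\partial M$. Since $A$ is uniformly elliptic, Moser's iteration based on
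\eqref{SP} (see \cite[Chapter 2]{SC}) yields, for $\theta=\alpha/(1+\alpha)$,
$$\sup_{sB}\psi\le C(t-s)^{-\gamma}\Big(\fint_{tB}\psi^\theta\Big)^{1/\theta}.$$
By \eqref{growth}, $\psi^\theta\le1+|\sigma_v|$ and $|\sigma_v|\le1+C\psi$. The
lemma follows.
\end{proof}

\section{Proof of Theorem \ref{thm2}}

The following lemma, proved in the appendix, reduces the theorem to regular
solutions.

\begin{lem}\label{approx}
Let $u$ and $B$ be as in Theorem \ref{thm2}, with $f\in L^q_\loc(\Omega)$ for
some $1\le q\le2$. There are regular solutions $u_k$ in $4B$, with $c_0=1$ and
$\epsilon=1/k$, whose data converge to $f$ in $L^q(4B)$ and whose stress fields
converge to $\sigma$ in $L^1(4B)$.
\end{lem}

Let $\Mx F(x)$ be the supremum of the averages of $|F|$ over all open balls of
radius at most $2r$ which contain $x$. By \eqref{SP}, $\Mx$ is of weak type
$(1,1)$ and is bounded on $L^q$ for $q>1$. Our main estimate is the following.

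\begin{lem}\label{key}
Let $B=B(z,r)$, and let $u$ be a regular solution with datum $f$ in a
neighbourhood of $\overline{2B}$. Put $\sigma=\A(\nb u)$ and
$F=(|f|+|\sigma|/r)\mathbf 1_{2B}$. For every $\lambda>0$ there is a smooth
vector field $X$ on $M$ such that $X=\sigma$ in a neighbourhood of
$B\cap\{\Mx F\le\lambda\}$ and
\begin{equation}\label{keyest}
\int_M\big(|\nb X|^2+r^{-2}|X|^2\big)\le C\int_M\min\{\Mx F,\lambda\}^2.
\end{equation}
\end{lem}

Its proof rests on a comparison estimate.

\begin{lem}\label{comp}
Let $B$ be a ball of radius $\rho\le r$ with $\overline{4B}\ne M$. Let $u$ be a
regular solution with datum $f$ in a neighbourhood of $\overline{4B}$, and put
$\sigma=\A(\nb u)$. There is a regular solution $v$ in $4B$ with datum $0$ such
that $\sigma_v=\A(\nb v)$ satisfies
\begin{align}
\fint_B|\sigma-\sigma_v|&\le\eta\osc(|\sigma|;4B)+C_\eta\,\rho\fint_{4B}|f|
\quad\text{for every }\eta>0,\label{comp1}\\
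\sup_B|\sigma_v|&\le C\fint_{4B}(|\sigma|+\rho|f|).\label{comp2}
\end{align}
\end{lem}

\begin{proof}
By scaling we may assume that $\rho=1$ and $m(B)=1$. Since
$\overline{4B}\ne M$, the quantity $\|\nb\phi\|_{L^p}$ is an equivalent norm on
$\mathcal V(4B)$. Let $v$ minimize $\int_{4B}(|\nb v|^2+\epsilon)^{p/2}$ over
$u+\mathcal V(4B)$. It is a regular solution with datum $0$. Set
$$w=u-v,\qquad\tau=\sigma-\sigma_v,\qquad e=\la\tau,\nb w\ra\ge0,$$
$$\Lambda=\fint_{4B}|\sigma|,\qquad O=\osc(|\sigma|;4B),\qquad
\delta=\fint_{4B}|f|,\qquad T(t)=\int_{tB}|\tau|.$$
If $\delta=0$, then $v=u$ and Lemma \ref{lip} gives the result. So let
$\delta>0$.

Fix $2\le s<t\le3$ and put
$$R=\frac1{t-s},\qquad\mu=O+\delta+T(t),\qquad
\theta=\frac{\alpha(\chi-1)}{1+\beta}\le\alpha.$$
In this proof $x\preceq y$ means $x\le CR^\gamma y$. We claim that
\begin{equation}\label{claim}
T(s)\preceq L^{-\theta}\mu+L^{1+1/\alpha}\delta\quad\text{for all }L\ge1.
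\end{equation}
Both sides scale in the same way under normalization. So in Steps 1--4, where
\eqref{claim} is proved, we assume that $\Lambda+\delta+T(t)=1$ and $b(1)=1$.
Then $\mu\le2$.

\smallskip
{\it Step 1. Energy between two levels of $w$.}
Let $J\subset\R$ be a bounded interval and
$\psi(y)=\int_0^y\mathbf 1_J$. Then $|\psi|\le|J|$ and
$\psi(w)\in\mathcal V(4B)$. We have $\int\la\tau,\nb\phi\ra=\int f\phi$ for all
$\phi\in\mathcal V(4B)$. Take first $\phi=\psi(w)$, and then $\psi(w)$ times a
cut-off function which equals $1$ on $sB$ and is supported in $tB$. This gives
\begin{equation}\label{slab}
\int_{4B\cap\{w\in J\}}e\le C|J|\delta,\qquad
\int_{sB\cap\{w\in J\}}e\preceq|J|\mu.
\end{equation}

{\it Step 2. The exceptional set.}
Since $\int_{tB}|\sigma_v|\le C\Lambda+T(t)\le C$, Lemma \ref{lip} and
\eqref{growth} give $|\nb v|\preceq1$ in $sB$. Let
$$Z=\{x\in sB:|\sigma|<1/4,\ |\nb w|<1\}.$$
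If $\Lambda\ge1/2$, then $m(Z)\le CO$ by Chebyshev's inequality. If
$\Lambda<1/2$, then $\mu\ge1/2$. In both cases
\begin{equation}\label{Z}
m(Z)\le C\mu.
\end{equation}
Define $b_1(y)=ya(1+y)$. Then $\alpha\le yb_1'/b_1\le\beta$, so $b_1$ satisfies
\eqref{growth}. Also $b_1(y)\approx y$ for $y\le4$.

In $sB\setminus Z$ we have
$c(1+|\nb w|)\le|\nb u|+|\nb v|\preceq1+|\nb w|$. By \eqref{mono},
$|\tau|\preceq b_1(|\nb w|)$ and $|\nb w|\,b_1(|\nb w|)\preceq e$ there.
Considering the cases $|\nb w|\le y$ and $|\nb w|>y$, we get for every $y>0$
\begin{equation}\label{young}
|\nb w|\le y+CR^\gamma\frac e{b_1(y)},\qquad
|\tau|\preceq b_1(y)+\frac ey\qquad\text{in }sB\setminus Z.
\end{equation}
In $Z$ the number $\ell=|\nb u|+|\nb v|$ satisfies $|\nb w|\le\ell\le3$, and
$a(\ell)\le C\ell^{\alpha-1}$. By \eqref{mono}, $|\tau|\le C|\nb w|^\alpha$ and
$e\ge c|\tau||\nb w|$. Therefore
\begin{equation}\label{onZ}
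|\tau|\le C,\qquad|\tau|\le L^{-1}+CL^{1/\alpha}e\qquad\text{in }Z.
\end{equation}

{\it Step 3. Decay of the level sets.}
Let $w_0$ be a median of $w$ in $sB$, and let $S_k=\{x\in sB:|w-w_0|>k\}$. We
show that
\begin{equation}\label{decay}
\omega(k):=b_1(k)\,m(S_k)^{1/\chi}\preceq\mu\quad\text{for all }k\ge\mu.
\end{equation}
Each of the two functions $\min\{(\pm(w-w_0)-k)_+,k\}$ vanishes on half of
$sB$. Hence, for $0<y\le k$, \eqref{SP} gives
$$k\,m(S_{2k})^{1/\chi}\le C\int_{S_k\setminus S_{2k}}|\nb w|
\le Cy\,m(S_k)+CR^\gamma\frac{k\mu}{b_1(y)}.$$
Outside $Z$, the second inequality follows from \eqref{young} and \eqref{slab}.
The part of the integral over $Z$ is at most $y\,m(S_k)$ if $y\ge1$. If $y<1$,
it is at most $C\mu\le Ck\mu/b_1(y)$, by \eqref{Z}.

Take $y=\vartheta k$ with $0<\vartheta<1$. Since $m(S_k)\le Cm(S_k)^{1/\chi}$,
$$\omega(2k)\le C\vartheta\,\omega(k)+C\vartheta^{-\beta}R^\gamma\mu.$$
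Fix $\vartheta$ so that the first coefficient is at most $1/2$. As
$\omega(k)\le C\mu$ for $\mu\le k\le2\mu$, induction gives \eqref{decay}.

\smallskip
{\it Step 4. Proof of \eqref{claim}.}
Let $k=L\mu$ with $L\ge1$. Then $b_1(k)\ge cL^\alpha\mu$, and \eqref{decay}
implies
$$b_1(k)\,m(S_k)\preceq\mu\Big(\frac\mu{b_1(k)}\Big)^{\chi-1}
\preceq\mu L^{-(1+\beta)\theta}.$$
By \eqref{slab} and \eqref{young} with $y=L^\theta k$,
$$\int_{(S_k\setminus S_{2k})\setminus Z}|\tau|
\preceq L^{\beta\theta}b_1(k)\,m(S_k)+L^{-\theta}\mu\preceq L^{-\theta}\mu.$$
Replacing $L$ by $2^iL$ and summing over $i\ge0$, we get
$$\int_{S_{L\mu}\setminus Z}|\tau|\preceq L^{-\theta}\mu.$$
Next, the first bound in \eqref{slab} and \eqref{young} with $y=\mu/L$ give
$$\int_{(sB\setminus S_{L\mu})\setminus Z}|\tau|\preceq L^{-1}\mu+L^2\delta.$$
Finally, note that $2L\ge\mu$. By \eqref{onZ}, \eqref{Z}, \eqref{slab} and
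\eqref{decay},
$$\int_Z|\tau|\le\frac{m(Z)}L+CL^{1/\alpha}\int_{sB\setminus S_{2L}}e+Cm(S_{2L})
\preceq L^{-1}\mu+L^{1+1/\alpha}\delta+L^{-\alpha}\mu.$$
Since $\theta\le\alpha\le1$, the sum of the last three estimates gives
\eqref{claim}.

\smallskip
{\it Step 5. Conclusion.}
We now drop the normalization. Let $C_1R^{\gamma_1}$, with $C_1\ge1$, be the
factor implicit in \eqref{claim}. For $0<\eta\le1/2$ take
$L=(C_1R^{\gamma_1}/\eta)^{1/\theta}$. Then
$$T(s)\le\tfrac12T(t)+\eta O+C_\eta(t-s)^{-\gamma}\delta\qquad(2\le s<t\le3),$$
with $\gamma$ independent of $\eta$. By \eqref{iter},
$T(2)\le C\eta O+C_\eta\delta$, which proves \eqref{comp1}. Since
$O\le2\Lambda$, it also gives $\int_{2B}|\sigma_v|\le C(\Lambda+\delta)$, and
\eqref{comp2} follows from Lemma \ref{lip}.
\end{proof}

With Lemma \ref{comp} at hand, we can construct the field $X$.

\begin{proof}[Proof of Lemma \ref{key}]
Let $G=\{\Mx F\le\lambda\}$, which is closed, and let
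$\Phi=\min\{\Mx F,\lambda\}$. If $G\cap B=\emptyset$, take $X=0$. So assume that
$G\cap B\ne\emptyset$. Then $\fint_{2B}F\le\lambda$.

\smallskip
{\it Step 1. A finite Whitney covering.}
The function $F$ is uniformly continuous in $2B$, and so $F\le\Mx F$ there.
Choose $0<d_0<\min\{r/100,\operatorname{diam}M\}$ so small that
\begin{equation}\label{near}
F(x)\le2\Phi(x)\quad\text{whenever }x\in\tfrac{15}8B\text{ and }d(x,G)\le2d_0.
\end{equation}
No constant will depend on $d_0$. Define the $10^{-3}$-Lipschitz function
$$\rho(x)=10^{-3}\min\{r,\max\{d(x,G),d_0\}\}.$$
Take a maximal family of points $x_j\in\frac74B$ such that the balls
$B(x_j,\rho(x_j)/5)$ are disjoint. This family is finite. Put $r_j=\rho(x_j)$
and $B_j=B(x_j,r_j)$. The balls $\frac12B_j$ cover $\frac74B$. Moreover,
$8B_j\subset\frac{15}8B$ and $\overline{8B_j}\ne M$.

Write $k\sim j$ if $8B_k\cap8B_j\ne\emptyset$. In that case $r_k\approx r_j$ and
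$m(B_k)\approx m(B_j)$. By \eqref{SP}, each $j$ has at most $C$ such neighbours.
Choose $0\le\phi_j\in C_c^\infty(B_j)$ with $|\nb\phi_j|\le C/r_j$,
$\sum_j\phi_j\le1$, and $\sum_j\phi_j=1$ in $\frac74B$. Choose also
$\zeta\in C_c^\infty(\frac32B)$ with $0\le\zeta\le1$, $\zeta=1$ in $B$ and
$|\nb\zeta|\le C/r$.

Call $j$ {\it near} if $d(x_j,G)\le d_0$, and {\it far} otherwise. If $j$ is
far, then $8B_j\cap G=\emptyset$, so $\Phi=\lambda$ in $8B_j$. In addition,
\begin{equation}\label{far}
\fint_{8B_j}F\le C\lambda.
\end{equation}
Indeed, if $d(x_j,G)<r$, then the ball $2000B_j$ has radius less than $2r$ and
meets $G$. Otherwise $r_j=r/1000$, and we use $\fint_{2B}F\le\lambda$.

\smallskip
{\it Step 2. The field $X$.}
For near $j$ let $\sigma_j=\sigma$. For far $j$ let $\sigma_j$ be the field
given by Lemma \ref{comp} for the ball $2B_j$. Define the admissible fields
$$Y=\zeta\sigma,\qquad X_j=\zeta\sigma_j,\qquad X=\sum_j\phi_jX_j,\qquad
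V_j=X_j-X,$$
where $X_j$ and $V_j$ are defined in $8B_j$. The field $X$ has compact support.
It equals $\sigma$ in a neighbourhood of $B\cap G$, because the supports of the
$\phi_j$ with $j$ far do not meet $G$.

For near $j$ we use \eqref{near}, and for far $j$ we use \eqref{comp2} and
\eqref{far}. In both cases $r^{-1}|\sigma_j|+|\dv_h\sigma_j|\le C\Phi$ in
$2B_j$. With Lemma \ref{point} this gives
\begin{equation}\label{Xj}
r^{-1}|X_j|+|\dv_hX_j|\le C\Phi,\qquad
c|\nb X_j|^2\le Q(X_j)+C\Phi^2\qquad\text{in }2B_j.
\end{equation}
In particular, $|X|\le Cr\Phi$ in $M$, and
$\kappa(|X|^2+|V_j|^2)\le C\Phi^2$ in $2B_j$. Put $d_j=\fint_{2B_j}|Y-X_j|$ and
\begin{gather*}
I=\int_M\big[|\nb X|^2+(\dv_hX)^2\big],\qquad P=\int_M\Phi^2,\\
D_0=\sum_j\frac{d_j^2}{r_j^2}\,m(B_j),\qquad
D_1=\sum_j\frac1{r_j^2}\int_{B_j}|V_j|^2,\qquad
D_2=\sum_j\int_{B_j}|\nb V_j|^2.
\end{gather*}
All these quantities are finite. It remains to prove that $I\le CP$.

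\smallskip
{\it Step 3. The gluing errors are small.}
Our fields vanish outside the support of $\zeta$, and $\sum_j\phi_j=1$ near that
support. Thus $Y-X=\sum_k\phi_k(Y-X_k)$, and
\begin{equation}\label{neigh}
\fint_{8B_j}|Y-X|+\fint_{2B_j}|V_j|\le C\sum_{k\sim j}d_k.
\end{equation}
For near $j$ we have $d_j=0$. Let $j$ be far, and put
$\zeta_j=\sup_{8B_j}\zeta$. By \eqref{comp1} and \eqref{far}, for $0<\eta<1$,
$$d_j\le\eta\osc(\zeta_j|\sigma|;8B_j)+C_\eta\lambda r_j.$$
In $8B_j$ we have $|\zeta_j|\sigma|-|X||\le Cr_jF+|Y-X|$. So \eqref{far},
\eqref{neigh} and the Poincar\'e inequality for the function $|X|$ give
$$d_j\le C\eta r_j\Big(\fint_{8B_j}|\nb X|^2\Big)^{1/2}
+C\eta\sum_{k\sim j}d_k+C_\eta\lambda r_j.$$
We square this, multiply by $m(B_j)/r_j^2$ and sum over the far indices. Since
$\lambda^2m(B_j)=\int_{B_j}\Phi^2$, we get $D_0\le C\eta^2(I+D_0)+C_\eta P$.
Hence
\begin{equation}\label{D0}
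D_0\le\eta I+C_\eta P\quad\text{for every }\eta>0.
\end{equation}

Next put $\Psi=|\nb X|+|\dv_hX|+\Phi$. For every $j$, \eqref{Xj} implies
$$c|\nb V_j|^2\le Q(V_j)+C\Psi^2,\qquad
(\dv_hV_j)^2+\kappa|V_j|^2\le C\Psi^2\qquad\text{in }2B_j.$$
Apply \eqref{intboch} to $V_j$, with $\phi$ the square of a cut-off function,
and use Young's inequality. For $1\le s<t\le2$ we obtain
$$\|\nb V_j\|_{L^2(sB_j)}\le C\|\Psi\|_{L^2(2B_j)}
+\frac C{(t-s)r_j}\|V_j\|_{L^2(tB_j)}.$$
Now use \eqref{interp} in $tB_j$ with $\theta=c(t-s)$, and then \eqref{iter}.
This gives
$$\int_{B_j}|\nb V_j|^2\le C\int_{2B_j}\Psi^2
+C\frac{m(B_j)}{r_j^2}\Big(\fint_{2B_j}|V_j|\Big)^2.$$
Summing over $j$ and using \eqref{neigh} and \eqref{D0}, we find
\begin{equation}\label{D2}
D_2\le C(I+P).
\end{equation}
By \eqref{interp} and \eqref{neigh}, we also have
$D_1\le2\theta^2D_2+C_\theta D_0$ for $0<\theta\le1$. Choosing first $\theta$
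small, and then the parameter in \eqref{D0}, we conclude that
\begin{equation}\label{D1}
D_1\le\eta I+C_\eta P\quad\text{for every }\eta>0.
\end{equation}

{\it Step 4. The Bochner formula for the glued field.}
Let $E=\sum_jV_j\otimes d\phi_j$, so that $\int|E|^2\le CD_1$. Differentiating
the identity $\sum_j\phi_jV_j=0$ gives $\sum_j\phi_j\nb V_j=-E$. Therefore
\begin{equation}\label{dX}
\nb X=\sum_j\phi_j\nb X_j+E,\qquad\dv_hX=\sum_j\phi_j\dv_hX_j+\tr E.
\end{equation}
Expanding $Q(X_j)=Q(X+V_j)$, we also get
\begin{equation}\label{var}
\sum_j\phi_jQ(X_j)=Q(X)-2\tr(\nb X\circ E)+\sum_j\phi_jQ(V_j).
\end{equation}
By \eqref{Xj} and \eqref{dX}, the function $C(\Phi+|E|)$ bounds $|\dv_hX|$ in
$M$ and $|\dv_hV_j|$ in $B_j$. The same two formulas and the convexity of
$|\cdot|^2$ give
\begin{equation}\label{I}
cI\le\int\sum_j\phi_jQ(X_j)+C(P+D_1).
\end{equation}
Apply \eqref{intboch} to $X$, with $\phi=1$ near its support, and to each $V_j$,
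with $\phi=\phi_j$. We obtain
$$\int Q(X)\le C(P+D_1),\qquad
\sum_j\int\phi_jQ(V_j)\le C(P+D_1)+C(D_1D_2)^{1/2}.$$
Insert these bounds into \eqref{var} and \eqref{I}. By \eqref{D2},
$$I\le C(P+D_1)+CD_1^{1/2}(I+P)^{1/2},$$
and so $I\le C(P+D_1)$. Finally, \eqref{D1} with $\eta$ small gives $I\le CP$.
\end{proof}

Theorem \ref{thm2} now follows by integrating in $\lambda$ and passing to the
limit.

\begin{proof}[Proof of Theorem \ref{thm2}]
(i) First let $u$ be a regular solution in $4B$, with $\sigma=\A(\nb u)$, and
let $F$ be as in Lemma \ref{key}. That lemma gives
$$\int_{B\cap\{\Mx F\le\lambda\}}|\nb\sigma|^2
\le C\int_M\min\{\Mx F,\lambda\}^2\quad\text{for all }\lambda>0.$$
If $F\not\equiv0$, then $0<\Mx F<\infty$ in $B$. For $q<2$, multiply by
$(2-q)\lambda^{q-3}$ and integrate over $(0,\infty)$. For $q=2$, let
$\lambda\to\infty$. In both cases
$$\int_B|\nb\sigma|^2(\Mx F)^{q-2}\le C\int_M(\Mx F)^q.$$
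By H\"older's inequality and the maximal theorem,
\begin{equation}\label{Lq}
\|\nb\sigma\|_{L^q(B)}\le C\|\Mx F\|_{L^q(M)}
\le C_q\big(\|f\|_{L^q(2B)}+r^{-1}\|\sigma\|_{L^q(2B)}\big).
\end{equation}
This is trivially true if $F\equiv0$.

For $1\le s<t\le2$, cover $sB$ by balls of radius $(t-s)r/4$, centred in $sB$,
whose doubles have bounded overlap. Applying \eqref{Lq} to each of them gives
$$\|\nb\sigma\|_{L^q(sB)}\le C_q\|f\|_{L^q(2B)}
+\frac{C_q}{(t-s)r}\|\sigma\|_{L^q(tB)}.$$
Then \eqref{interp} and \eqref{iter} yield \eqref{main2} for regular solutions.

For a weak solution, let $\sigma_k$ be the stress fields from Lemma
\ref{approx}. By \eqref{main2} and \eqref{interp}, they are bounded in
$W^{1,q}(B)$. Hence $\sigma\in W^{1,q}(B)$, and \eqref{main2} follows by lower
semicontinuity.

If $\Omega=M$, cover $M$ by balls of radius $r$ whose fourfold dilates have
bounded overlap. For $\sqrt\kappa\,r\le1$ we obtain
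$\|\nb\sigma\|_{L^q}\le C(N,p,q)(\|f\|_{L^q}+r^{-1}\|\sigma\|_{L^q})$. Take
$r=\kappa^{-1/2}$, or let $r\to\infty$ if $\kappa=0$. This proves
\eqref{global}.

(ii) The weak type bound for $\Mx$ gives
$$m(\{\Mx F>\lambda\})\le\frac C\lambda\|F\|_{L^1},\qquad
\int_M\min\{\Mx F,\lambda\}^2=\int_0^\lambda2t\,m(\{\Mx F>t\})\,dt
\le C\lambda\|F\|_{L^1}.$$
So Lemma \ref{key} proves \eqref{lusin} for regular solutions. Apply this to the
solutions from Lemma \ref{approx} with $q=1$. By \eqref{keyest}, the resulting
fields $X^k$ are bounded in $W^{1,2}(B)$. Along a subsequence, $X^k\to X$ weakly
in $W^{1,2}(B)$ and a.e., and $\sigma_k\to\sigma$ a.e. By Fatou's lemma,
$$m(B\cap\{X\ne\sigma\})\le\liminf_{k\to\infty}m(B\cap\{X^k\ne\sigma_k\}),$$
and \eqref{lusin} follows.

A Sobolev field is approximately differentiable a.e. Hence $\sigma$ has
approximate gradient $\nb X$ a.e.\ in $\{X=\sigma\}$. Letting
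$\lambda\to\infty$, we see that $\sigma$ is approximately differentiable a.e.\
in $B$. Up to a null set,
$B\cap\{|\nb\sigma|>\lambda\}\subset\{X\ne\sigma\}\cup\{|\nb X|>\lambda\}$, so
Chebyshev's inequality gives the last assertion.
\end{proof}

We close this section by relating the proof to earlier arguments and recording
two consequences.

\begin{rem}
(i) Testing with truncations, as in \eqref{slab}, goes back to
Boccardo--Gallou\"et \cite{BG}. In $\R^n$, comparison estimates which are linear
in the datum were developed by Kuusi--Mingione \cite{KM} (see also \cite{AKM}),
and comparison estimates for $p$ close to $1$ by Nguyen--Phuc \cite{NP}. The
linearization in \cite{KM,AKM} relies on the decay of the oscillation of
$\nb v$. No uniform decay of this kind holds under \eqref{H}, as flat cones and
convex wedges show. Lemma \ref{comp} uses only an upper bound for $|\nb v|$.

(ii) Modifying a function where a maximal function is large is the idea of the
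Calder\'on--Zygmund decomposition and of the Lipschitz truncation \cite{AF}. The
integration in $\lambda$ follows Lewis \cite{Le}. Here the modification is made
with stress fields of solutions, so that Lemma \ref{point} remains available on
each piece.

(iii) The limit arguments above use only that $\sigma_k\to\sigma$ in $L^1$ and
that the data are bounded in $L^q$. Thus Theorem \ref{thm2} extends to solutions
obtained as such limits of weak solutions. In particular, part (ii) covers
measure data, with $\int_{4B}|f|$ replaced by $\liminf_k\int_{4B}|f_k|$.

(iv) Let $(M,g)$ be any compact connected manifold with smooth boundary, for
instance a smooth nonconvex domain in $\R^n$. As in \cite{Wa}, we make the
boundary convex by a conformal change. Choose a smooth $\varphi$ with
$\partial_\nu\varphi$ large, and put $\tilde g=e^{2\varphi}g$ and
$h=(n-p)\varphi$. The equation $-\Delta_pu=f$ becomes \eqref{eq} for
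$(\tilde g,h)$, with stress field $e^{-p\varphi}\sigma$ and datum
$e^{-p\varphi}f$. The new second fundamental form is
$e^\varphi(\II+\partial_\nu\varphi\,g)$, and the new weighted mean curvature is
$e^{-\varphi}(\tr\II+(p-1)\partial_\nu\varphi)$. So \eqref{H} holds with $N=n+1$
and some $\kappa$. Hence weak solutions of both boundary value problems satisfy
$\sigma\in W^{1,q}(M)$ whenever $f\in L^q(M)$ and $1<q\le2$.
\end{rem}

\section{Proof of Theorem \ref{thm1}}

\begin{proof}[Proof of parts (i) and (ii)]
The lower bound in \eqref{main1} follows from $f=-\dv\sigma$. As in Section 3,
part (ii) follows once we find, for each $\lambda>0$, a field
$X\in W^{1,2}(\Omega)$ with
\begin{equation}\label{lusin1}
\lambda|\{X\ne\sigma\}|+\frac1\lambda\int_\Omega|\nb X|^2\,dx
\le C_*\|f\|_{L^1(\Omega)},\qquad C_*=C_*(n,p).
\end{equation}
Suppose first that $\Omega$ is smooth and $f\in C_c^\infty(\Omega)$. Then
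$M=\overline\Omega$ satisfies \eqref{H} with $h=0$, $\kappa=0$ and $N=n$. So
\eqref{global} gives \eqref{main1}, and \eqref{lusin} with $r$ large gives
\eqref{lusin1}.

Both estimates are stable under the following limits. Let $\Omega_k$ be a
nondecreasing sequence of convex domains with union $\Omega$. Suppose that
$\sigma_k$ satisfies the estimate in $\Omega_k$ with datum $f_k$, that the
relevant norms of $f_k$ converge to that of $f$, and that $\sigma_k\to\sigma$
a.e. For \eqref{main1}, the Poincar\'e inequality and the a.e.\ convergence show
that $\sigma_k$ is bounded in $W^{1,q}_\loc(\Omega)$. Lower semicontinuity gives
the bound for $\nb\sigma$, and then $\sigma\in W^{1,q}(\Omega)$ by the
Poincar\'e inequality in $\Omega$.

For \eqref{lusin1}, if $\lambda|\Omega|\le2C_*\|f\|_{L^1}$, then $X=0$ works with
the constant $2C_*$. Otherwise, for large $k$, the field $X^k$ belonging to
$\sigma_k$ agrees with $\sigma_k$ on a set of measure at least $|\Omega|/3$. By
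Egorov's theorem and the Poincar\'e inequality, $X^k$ is bounded in
$W^{1,2}_\loc(\Omega)$. We then pass to the limit as in the proof of Theorem
\ref{thm2}(ii).

Now let $\Omega$ be any bounded convex domain, and let $f\in C_c^\infty(\Omega)$,
with mean zero in the Neumann case. Choose smooth convex domains
$\Omega_k\uparrow\Omega$ which contain the support of $f$. The solution $u_k$ in
$\Omega_k$ minimizes $J_k(v)=\int_{\Omega_k}(\frac1p|\nb v|^p-fv)\,dx$, and $u$
minimizes the corresponding functional $J$ in $\Omega$. We have
$\limsup_kJ_k(u_k)\le J(u)$. In the Dirichlet case this follows from the density
of $C_c^\infty(\Omega)$, and in the Neumann case from $J_k(u_k)\le J_k(u)$.

The fields $\mathbf 1_{\Omega_k}\nb u_k$ are bounded in $L^p(\Omega)$. By lower
semicontinuity, each of their weak limits is the gradient of a minimizer of $J$,
and the $L^p$ norms converge. Hence $\mathbf 1_{\Omega_k}\nb u_k\to\nb u$ in
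$L^p(\Omega)$, and a.e.\ along a subsequence. So both estimates hold for such
$f$. For general $f$, we take $\Omega_k=\Omega$ and approximate $f$ in $L^q$, or
in $L^1$, by such data.
\end{proof}

\begin{proof}[Proof of part (iii)]
Let $q=1$. In the unit ball take $f=|x|^{-n}\log^{-2}(e/|x|)\in L^1$.
Approximating $f$ by radial data, we see that the Dirichlet solution has
$$\sigma=-\frac x{|x|^n\log(e/|x|)}.$$
Thus $|\nb\sigma|\ge|\sigma|/|x|$, which is not integrable. For the Neumann
problem subtract the mean of $f$. This changes $\sigma$ by a multiple of $x$.

Now let $q>2$. The data below are bounded, so we may assume that $q<\infty$. Put
$$\varrho=\Big(1-\frac2q\Big)\min\Big\{1,\frac1{p-1}\Big\},$$
and fix $k\in(1,1+\varrho)$. For $0<\delta<1/2$ let $\psi(x)=x_n-\delta|x|$. In
the cone $\{\psi>0\}$,
$$\Delta_p(\psi^k)=(k\psi^{k-1})^{p-1}
\Big[\Delta_p\psi+(k-1)(p-1)\frac{|\nb\psi|^p}\psi\Big].$$
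Here $\frac12\le|\nb\psi|\le\frac32$, $\psi\le|x|$ and
$|\Delta_p\psi|\le C(n,p)\delta/|x|$. We fix $\delta$ so small that
$\Delta_p(\psi^k)\ge0$ in this cone. Define
$$\Omega=\{x:\ x_n>\tfrac\delta2|x_1|,\ |x|<2\},\qquad
\Gamma=\{y:\ y_1=y_n=0,\ |y|<\tfrac12\}.$$
When $n=2$, the set $\Gamma$ is a single point.

Let $U\in W^{1,p}(\Omega)$ be any nonnegative weak solution of $-\Delta_pU=1$ in
the open set $\Omega$. It is continuous and positive there. For $y\in\Gamma$,
the cone $y+\{\psi>0,\,|x|<1\}$ lies in $\Omega$, and its cap
$y+\{\psi\ge0,\,|x|=1\}$ is a compact subset of $\Omega$. Comparing $U$ with a
small multiple of $\psi^k(\cdot-y)$ in this cone, we get
\begin{equation}\label{lower}
U(y+te_n)\ge c_yt^k\qquad(0<t<1),\quad\text{with }c_y>0.
\end{equation}

For the Dirichlet problem take $f=1$. Then \eqref{lower} applies to $U=u$.

For the Neumann problem take $f=\operatorname{sign}x_1$, and let $u$ have mean
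zero. By uniqueness, $u$ is odd in $x_1$. Testing with
$\min\{u,0\}\mathbf 1_{\{x_1>0\}}$ shows that $u\ge0$ in
$\Omega^+=\Omega\cap\{x_1>0\}$. Reflect $u|_{\Omega^+}$ evenly across the face
$\{x_n=\frac\delta2x_1\}$. We obtain a nonnegative solution of $-\Delta_pU=1$ in
a copy of $\Omega$ rotated in the $(x_1,x_n)$-plane. So \eqref{lower} holds for
$u$, with $e_n$ replaced by the unit vector of that plane which points along the
face.

Suppose, in either case, that $\sigma\in W^{1,q}(\Omega)$. By Fubini's theorem
and Morrey's embedding, for a.e.\ $y\in\Gamma$ the restriction of $\sigma$ to
the planar sector $\Omega_y=\Omega\cap(y+\operatorname{span}\{e_1,e_n\})$
belongs to $C^{0,1-2/q}(\overline{\Omega_y})$. Since
$\nb u=|\sigma|^{\frac{2-p}{p-1}}\sigma$, it follows that
$u\in C^{1,\varrho}(\overline{\Omega_y})$. For a.e.\ $y$, the boundary condition
holds on both straight sides of $\Omega_y$. These sides are not parallel, so
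$\partial_1u(y)=\partial_nu(y)=0$. Also $u(y)=0$, by the boundary condition or
by oddness. Hence $|u(x)|\le C_y|x-y|^{1+\varrho}$ in $\overline{\Omega_y}$.
Since $k<1+\varrho$, this contradicts \eqref{lower}.
\end{proof}

\appendix
\section{Proof of Lemma \ref{approx}}

Let $U=4B$ if $\overline{4B}\ne M$. Otherwise $M$ is compact and $\Omega=M$, and
we let $U=M$. Write $\mathcal V=\mathcal V(U)$, and define
$\ell\in\mathcal V^*$ by $\ell(\phi)=\int_U\la\sigma,\nb\phi\ra$. Then
\begin{equation}\label{pair}
\ell(\phi)=\int_Uf\phi\quad\text{for all }\phi\in\mathcal V\cap L^{q'}(U).
\end{equation}
Indeed, a bounded $\phi\in\mathcal V$ is the limit, in $W^{1,p}$ and a.e., of
uniformly bounded test functions. The general case follows by truncation and
dominated convergence.

We claim that there are $f_k\in C_c^\infty(U\setminus\partial M)$ with
$f_k\to f$ in $L^q(U)$ and $f_k\to\ell$ in $\mathcal V^*$. Since $\mathcal V$ is
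reflexive, a continuous linear functional on $L^q(U)\times\mathcal V^*$ is a
pair $(\phi_1,\phi_2)\in L^{q'}(U)\times\mathcal V$. Suppose that it vanishes at
$(\psi,\psi)$ for all $\psi\in C_c^\infty(U\setminus\partial M)$. Then
$\phi_1=-\phi_2$ a.e., and by \eqref{pair} it vanishes at $(f,\ell)$. The claim
follows from the Hahn--Banach theorem.

The quantity $\|\nb\phi\|_{L^p}$ is an equivalent norm on $\mathcal V$, except
when $U=M$ and $\mathcal V$ contains the constants. In that case $\int_Mf=0$. We
then subtract from $f_k$ its mean, which tends to zero, and work modulo
constants.

On $u+\mathcal V$ consider the functionals
$$J_k(v)=\frac1p\int_U\Big(|\nb v|^2+\frac1k\Big)^{p/2}-\int_Uf_k(v-u),\qquad
J(v)=\frac1p\int_U|\nb v|^p-\ell(v-u).$$
The minimizer $u_k$ of $J_k$ is a weak, and hence regular, solution in $U$ with
datum $f_k$. The unique minimizer of $J$ is $u$. The functionals $J_k$ are
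uniformly coercive and converge to $J$ uniformly on bounded sets. So $(u_k)$ is
a bounded minimizing sequence for $J$. It follows that
$\nb u_k\rightharpoonup\nb u$ in $L^p(U)$ and that the norms converge. Therefore
$\nb u_k\to\nb u$ in $L^p(U)$, and
$$\Big(|\nb u_k|^2+\frac1k\Big)^{\frac{p-2}2}\nb u_k\to|\nb u|^{p-2}\nb u
\quad\text{in }L^{p'}(U),$$
hence also in $L^1(4B)$. \qed

\end{document}
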